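\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\fl}{\mathfrak l}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fc}{\mathfrak c}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}

\title{A short proof that almost flat manifolds bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Han, Huang and Zhang stated that an almost flat spin$^c$ manifold bounds an
orientable manifold, and that in odd dimensions it is a spin$^c$ boundary for
every spin$^c$ structure. We prove this by an elementary argument with
involutions, without index theory or integral Wu classes. The argument does not
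use the spin$^c$ hypothesis. It shows that every almost flat manifold bounds,
as conjectured by Farrell--Zdravkovska and Yau.
\end{abstract}

\maketitle

\section{Introduction}

A closed connected manifold $M$ of dimension $n\ge1$ is \emph{almost flat} if it
has Riemannian metrics of diameter at most $1$ with sectional curvature
arbitrarily close to $0$. By Gromov \cite{Gro} and Ruh \cite{Ruh}, $M$ is the
quotient of a nilmanifold by a free affine action of a finite group $G$, its
holonomy group. Homology and cohomology have coefficients in $\Z/2$ unless we
say otherwise.

\begin{theorem}\label{thm}
For every almost flat $n$-manifold $M$, the holonomy map $M\to BG$ sends the
fundamental class to $0\in H_n(BG)$. Consequently all Stiefel--Whitney numbers
of $M$ vanish, and $M$ bounds a compact manifold.
\end{theorem}

\begin{corollary}\label{cor}
Every orientable almost flat manifold, and in particular every almost flat
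spin$^c$ manifold, bounds a compact orientable manifold. An odd-dimensional
almost flat manifold, with any spin$^c$ structure, bounds a compact spin$^c$
manifold.
\end{corollary}

\subsection*{Previous results}
Farrell and Zdravkovska \cite{FZ} and Yau \cite{Yau} conjectured that almost
flat manifolds bound. Hamrick and Royster \cite{HR} proved this for flat
manifolds, after partial results of Gordon \cite{Gor}. Farrell and Zdravkovska
proved it when $G$ has order two or acts faithfully on the centre of the
nilpotent group. Upadhyay \cite{Upa} treated certain two-step cases. Davis and
Fang \cite{DF} proved it when the Sylow $2$-subgroup of $G$ is cyclic or
generalized quaternion, and noted that the case $G=\Z/2\times\Z/2$ was open.

The spin$^c$ case of Corollary~\ref{cor} is the main theorem of Han, Huang and
Zhang \cite[Theorem~1.1]{HHZ}. They construct integral lifts of the Wu classes,
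estimate denominators, and apply the Atiyah--Singer index theorem. This shows
that all products of Wu classes vanish on $[M]$. They then infer that all
Stiefel--Whitney numbers vanish \cite[proof of Lemma~3.4]{HHZ}.

That inference is not valid in general. The manifold $SU(3)/SO(3)$ has total Wu
class $1+v_2$, yet $w_2w_3\ne0$. It also fails for spin manifolds. By
\cite{And}, the square of $SU(3)/SO(3)$ is cobordant to a spin $10$-manifold,
which therefore does not bound. The Wu classes of a spin manifold lie in degrees
divisible by $4$ \cite[Appendix~E]{HS}, so all their products of degree $10$
vanish. We know of no earlier complete proof of \cite[Theorem~1.1]{HHZ}.

\subsection*{What is new}
We prove that theorem at full strength, and we remove the spin$^c$ hypothesis
from its first assertion. Integral Wu classes, denominator estimates and the
index theorem are replaced by one minimal counterexample argument
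(Section~\ref{sec:main}). Its only topological input is that the boundary of a
compact manifold is null-homologous in it. The classical descriptions of bordism
by characteristic numbers are used only at the end, as in \cite{HHZ}.

The use of commuting involutions and their fixed sets comes from Conner--Floyd
\cite{CF}, Gordon, and Hamrick--Royster. The Sylow reduction and the use of the
flat tangent bundle are as in \cite{DF}. The directed graph in Step~3 is
familiar from real Bott manifolds \cite{MP,CMO}. Earlier work obtained
involutions from central translations, of which a nilmanifold may have very few.
The new step is to replace the nilmanifold by a space of cubes in it, reminiscent
of those of Host and Kra \cite{HK}, and to use the reflections of the cube.

\section{Two standard lemmas}

\subsection*{Affine actions}
A \emph{nilmanifold} is a quotient $X=L/N$, where $L\neq1$ is a simply connected
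nilpotent Lie group and $N$ is a cocompact lattice. Let $\fl$ be the Lie algebra
of $L$. An action of a finite group $E$ on $X$ is \emph{affine} if there is a
homomorphism $E\to\Aut(\fl)=\Aut(L)$ such that
\[
 a\bigl(\exp(\xi)\,x\bigr)=\exp(a\xi)\,ax
 \qquad(a\in E,\ \xi\in\fl,\ x\in X).
\]
Differentiating the action of $L$ gives an $E$-equivariant isomorphism
$TX\cong X\times\fl$. For $A\le E$, the fixed set $X^A$ is thus a closed
submanifold with tangent bundle $X^A\times\fl^A$. Its components are orbits of
$L^A=\exp\fl^A$.

In this language the Gromov--Ruh theorem says that every almost flat manifold is
diffeomorphic to some $X/G$, where the finite group $G$ acts affinely and freely
on $X$, and faithfully on $\fl$.

We use Malcev's basic facts about lattices \cite[Chapter~5]{CG}. The $\Q$-span
$\fl_\Q$ of $\log N$ is a rational form of $\fl$, and $L_\Q=\exp\fl_\Q$ is a
subgroup of $L$. Every lattice contained in $L_\Q$ meets $\exp\fh$ in a
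cocompact lattice, for every rational subalgebra $\fh\subset\fl$. The first lemma
is needed only to know that certain orbits are compact.

\begin{lemma}\label{rational}
Let a finite group $E$ act affinely on $X$. After a change of base point,
$\fl_\Q$ is $E$-invariant, and for each $A\le E$ every component of $X^A$
contains a point whose stabilizer in $L$ lies in $L_\Q$.
\end{lemma}

\begin{proof}
An extension of a finite group with kernel $L_\Q$ or $L$ splits, and any two
splittings are conjugate by an element of the kernel. This follows by induction
along the lower central series, since $H^1$ and $H^2$ of a finite group vanish on
$\Q$-vector spaces.

Let $S$ be the stabilizer in $L\rtimes E$ of the base point $x_0$. It maps onto
$E$ with kernel $N$, so it normalizes $L_\Q$, and $L_\Q S$ is an extension of $E$
with kernel $L_\Q$. Hence $L_\Q S$ contains an $L$-conjugate of $E$. After moving
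$x_0$ we have $L_\Q S=L_\Q\rtimes E$, so $\fl_\Q$ is $E$-invariant.

If $lx_0\in X^A$, then $l^{-1}Al\subset S\subset L_\Q\rtimes E$. So
$l^{-1}Al=q^{-1}Aq$ for some $q\in L_\Q$, which means that $ql^{-1}\in L^A$.
Thus $qx_0$ lies in the same component of $X^A$ as $lx_0$, and its stabilizer
is $qNq^{-1}\subset L_\Q$.
\end{proof}

\subsection*{Essential fixed sets}
Let a finite group $G$ act freely on a closed $d$-manifold $F$, which may be
disconnected or empty. Call $F$ \emph{$G$-essential} if the classifying map
$F/G\to BG$ sends $[F/G]$ to a nonzero element of $H_d(BG)$. Equivalently, some
class in $H^d(BG)$ is nonzero on $[F/G]$. The second lemma is a form of the
Conner--Floyd argument. We write $C_G(g)$ for the centralizer of $g$.

\begin{lemma}\label{exchange}
Let $G$ be finite and let $\langle r\rangle$ have order $2$. Let
$G\times\langle r\rangle$ act smoothly on a closed manifold $Q$, with $G$ acting
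freely. Suppose that $TQ\cong Q\times V$ equivariantly, for a representation $V$
on which $r$ acts nontrivially. If $Q^r$ is $G$-essential, then $Q^{gr}$ is
$C_G(g)$-essential for some $g\in G$ of order exactly $2$.
\end{lemma}

\begin{proof}
Since $G$ acts freely, every nontrivial stabilizer is $\langle gr\rangle$ for
some $g\in G$ with $g^2=1$. The corresponding fixed sets $Q^{gr}$ are disjoint.
The normal bundle of $Q^{gr}$ is $Q^{gr}\times V_g$, where $V_g$ is the
$(-1)$-eigenspace of $gr$. Put $c_g=\dim V_g$ and $F_g=Q^{gr}/C_G(g)$, and let
$\nu_g\to F_g$ be the bundle associated with the representation $V_g$ of
$C_G(g)$.

Remove an invariant open tubular neighbourhood of $\bigcup Q^{gr}$ and divide by
$G\times\langle r\rangle$. The result is a compact manifold with a map to
$BG\times B\langle r\rangle$. Its boundary is the disjoint union, over conjugacy
classes of elements $g$ with $g^2=1$, of the projective bundles
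\[
 P(\nu_g)=\bigl(Q^{gr}\times S(V_g)\bigr)\big/
 \bigl(C_G(g)\times\langle gr\rangle\bigr).
\]
Here $P(\nu_g)$ is empty if $c_g=0$. By hypothesis $c_1\ge1$.

Choose $f\in H^{\dim F_1}(BG)$ that is nonzero on $[F_1]$, and let $t$ generate
$H^1(B\langle r\rangle)$. The class $ft^{c_1-1}$ is nonzero on $[P(\nu_1)]$ and
zero on the whole boundary. So it is nonzero on $[P(\nu_g)]$ for some $g\ne1$.

On $P(\nu_g)$ this class has the form $\sum_i f_iu^i$, where each $f_i$ comes
from $BC_G(g)$ and $u$ is the first Stiefel--Whitney class of the tautological
line bundle. Integration along the fibre sends $u^i$ to the dual
Stiefel--Whitney class $\bar w_{i-c_g+1}(\nu_g)$, which also comes from
$BC_G(g)$. Hence a class from $BC_G(g)$ is nonzero on $[F_g]$.
\end{proof}

\section{The main argument}\label{sec:main}

We need the following statement only for $A=1$. Allowing a general $A$ is what
makes the induction work.

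\begin{proposition}\label{main}
Let $G$ be a finite $2$-group, let $A\cong(\Z/2)^m$ with $m\ge0$, and let
$G\times A$ act affinely on a nilmanifold $X=L/N$. If $G$ acts freely on $X$ and
faithfully on $\fl$, then $X^A$ is not $G$-essential.
\end{proposition}

\begin{proof}
Suppose not. Among all counterexamples $(X,G,A)$, choose one with $|G|$ minimal
and, subject to that, with $\dim\fl^A$ minimal. Choose $\fl_\Q$ as in
Lemma~\ref{rational} for $E=G\times A$. Let $Z$ be the group of central elements
$z\in G$ with $z^2=1$. Since $G$ is a $2$-group, every nontrivial normal subgroup
of $G$ contains a nontrivial element of $Z$.

\medskip\noindent
\textbf{Step 1: commuting directions.}
By a \emph{weight space} we mean a nonzero subspace
\[
 W=\{w\in\fc:\ aw=\chi(a)w\ \text{ for all }a\in Z\times A\},
\]
where $\fc$ is a term of the lower central series of $\fl$ and
$\chi\colon Z\times A\to\{\pm1\}$ is a character. Each $\fc$ is a sum of weight
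spaces. A weight space $W$ is rational and $G$-invariant, and
$[W,W]\subset\fl^A$.

We claim that there are weight spaces $W_1,\dots,W_k$, with $k\ge1$, such that
\begin{gather}
 [\fl^A,W_i]=0\ \text{ for all }i,\qquad [W_i,W_j]=0\ \text{ for }i\ne j,
 \label{commute}\\
 G\text{ acts faithfully on }\fl^A+W_1+\dots+W_k. \label{faithful}
\end{gather}
Take $W_1$ in the last nonzero term of the series, which is central. Suppose that
$W_1,\dots,W_i$ have been chosen and that $G$ is not faithful on
$U=\fl^A+W_1+\dots+W_i$. Then some $z\ne1$ in $Z$ acts trivially on $U$. Let
$\fc$ be the last term of the series on which $z$ acts nontrivially, and let
$W_{i+1}\subset\fc$ be a weight space on which $z=-1$. Then $z$ acts as $-1$ on
$[U,W_{i+1}]$. This space lies in $[\fl,\fc]$, where $z$ acts as $+1$, so it is
zero. The kernel of the action of $G$ has become smaller, so the process stops.
This proves the claim. Write $\chi_i$ for the character of $W_i$.

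\medskip\noindent
\textbf{Step 2: a nilmanifold of cubes.}
Let $R=\{\pm1\}^k$, and let $r_i\in R$ have $-1$ in the $i$th place only. The
group $G\times R$ acts affinely on the nilmanifold $\Map(R,X)$, a product of
$2^k$ copies of $X$, by
\[
 (gr\cdot y)(\eps)=g\,y(r\eps).
\]
The action of $G$ is free. In the Lie algebra $\Map(R,\fl)$, let $\fh$ consist of
the maps
\[
 \eps\longmapsto \xi+\eps_1w_1+\dots+\eps_kw_k
 \qquad(\xi\in\fl^A,\ w_i\in W_i).
\]
By \eqref{commute}, the bracket of two such maps is the constant map with value
$[\xi,\xi']+\sum_i[w_i,w_i']\in\fl^A$. So $\fh$ is a nonzero rational subalgebra.
As a representation of $G\times R$ it is the external direct sum
\begin{equation}\label{sum}
 \fh\cong\fl^A\oplus W_1\oplus\dots\oplus W_k ,
\end{equation}
where $r_i$ acts as $-1$ on the summand $W_i$ and trivially on the others. By
\eqref{faithful}, $G$ acts faithfully on $\fh$.

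Identify points of $X^A$ with constant maps. The $(\exp\fh)$-orbit of such a
point consists of the maps
\begin{equation}\label{cube}
 y(\eps)=\exp(\eps_1w_1+\dots+\eps_kw_k)\,x\qquad(w_i\in W_i),
\end{equation}
with $x$ ranging over its component in $X^A$. So there are finitely many of these
orbits. They are compact by Lemma~\ref{rational} and the rationality of $\fh$,
and hence are nilmanifolds with Lie algebra $\fh$. The group $R$ preserves each
of them, and $G$ permutes them.

Each $a\in A$ permutes the values of the map \eqref{cube}, because $ax=x$ and
$aw_i=\pm w_i$. If the map is constant, its value therefore lies in $X^A$. Thus
$X^A$ is the disjoint union of the sets $Y^R$, as $Y$ runs over our orbits.
Writing $G_Y$ for the stabilizer of $Y$ in $G$, we get
$X^A/G=\coprod Y^R/G_Y$, with one $Y$ from each $G$-class. Hence some $Y^R$ is
$G_Y$-essential. Fix this $Y$. The triple $(Y,G_Y,R)$ is a counterexample, so
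$G_Y=G$ by minimality.

\medskip\noindent
\textbf{Step 3: what freeness forces.}
For a homomorphism $\phi\colon R\to G$, let
$R_\phi=\{\phi(r)r:r\in R\}\le G\times R$ be its graph. Call $\phi$
\emph{essential} if $Y^{R_\phi}$ is $C$-essential, where $C$ is the centralizer
of $\phi(R)$ in $G$. By Step~2, the trivial homomorphism is essential.

We claim that for every essential $\phi$ the elements $g_i=\phi(r_i)$ satisfy:
\begin{enumerate}
\item[(a)] $g_i\in Z$ and $\chi_i(g_i)=1$ for all $i$;
\item[(b)] $g_j=1$ for some $j$.
\end{enumerate}
The triple $(Y,C,R_\phi)$ is a counterexample. So $C=G$, that is, all $g_i$ lie
in $Z$. Take $y\in Y^{R_\phi}$, write it as in \eqref{cube}, and put
$p=y(1,\dots,1)$. Since the $w_i$ commute,
\begin{equation}\label{edge}
 g_ip=y(r_i)=\exp(-2w_i)\,p\qquad(1\le i\le k).
\end{equation}

Draw an arrow $i\to j$ whenever $\chi_j(g_i)=-1$, allowing $i=j$. Suppose that
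this directed graph has a cycle, and let $I$ be the vertex set of a shortest one.
Any further arrow within $I$ would give a shorter cycle, so each $j\in I$
receives exactly one arrow from $I$. Hence $h=\prod_{i\in I}g_i$ acts as $-1$ on
$W_j$ for every $j\in I$. In particular $h\ne1$. By \eqref{edge} we have
$hp=\exp(2w)\,p$ for some $w=\sum_{i\in I}\pm w_i$. But then
\[
 h\bigl(\exp(w)\,p\bigr)=\exp(-w)\exp(2w)\,p=\exp(w)\,p ,
\]
although $G$ acts freely on $X$. So the graph has no cycles. In particular it has
no loops, which proves (a).

By (a), $g_ir_i$ acts as $-1$ on the summand $W_i$ of \eqref{sum}. Therefore
$\fh^{R_\phi}\cong(\fl^A)^{\phi(R)}$. Since $(Y,G,R_\phi)$ is a counterexample
and $\dim\fl^A$ is minimal, every $g_i$ acts trivially on $\fl^A$. A nonempty
finite directed graph without cycles has a vertex $j$ with no outgoing arrow.
Then $g_j$ also acts trivially on every $W_i$, so $g_j=1$ by \eqref{faithful}.
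This proves (b).

\medskip\noindent
\textbf{Step 4: the contradiction.}
Choose an essential $\phi$ with as few indices $i$ satisfying $g_i=1$ as
possible. By (b) there is at least one such index $j$. Then $r_j\in R_\phi$. For
$i\ne j$, define $e_i\in\{0,1\}$ by $\chi_j(g_i)=(-1)^{e_i}$, and put
\[
 B=\langle\, g_ir_ir_j^{e_i}:\ i\ne j\,\rangle .
\]
This is a central subgroup of $G\times R$. It acts trivially on the summand $W_j$
of \eqref{sum}, and $R_\phi=B\times\langle r_j\rangle$.

Apply Lemma~\ref{exchange} with $Q=Y^B$, $V=\fh^B$ and $r=r_j$. Its hypotheses
hold, because $r_j=-1$ on $W_j\subset V$ and $Q^{r_j}=Y^{R_\phi}$ is
$G$-essential. We obtain $g\in G$ of order $2$ such that the fixed set of
$B\times\langle gr_j\rangle$ in $Y$ is $C_G(g)$-essential. This group is the
graph of the homomorphism $\phi'$ given by
\[
 \phi'(r_j)=g,\qquad \phi'(r_i)=g_i\,g^{e_i}\quad(i\ne j).
\]
The centralizer of $\phi'(R)$ is $C_G(g)$, so $\phi'$ is essential. By (a) for
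$\phi'$, we have $g\in Z$ and $\chi_j(g)=1$.

If $e_i=0$, then $\phi'(r_i)=g_i$. If $e_i=1$, then $\chi_j(\phi'(r_i))=-1$, so
$\phi'(r_i)\ne1$. Finally, $\phi'(r_j)=g\ne1$. Thus $\phi'$ sends fewer of the
$r_i$ to $1$ than $\phi$ does, contrary to the choice of $\phi$.
\end{proof}

\section{Proofs of Theorem \ref{thm} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{thm}]
Write $M=X/G$ as in the Gromov--Ruh theorem, and let $P$ be a Sylow $2$-subgroup
of $G$. By Proposition~\ref{main} with $A=1$, the class $[X/P]$ maps to zero in
$H_n(BP)$, and hence in $H_n(BG)$. The covering $X/P\to M$ has odd degree, so it
sends $[X/P]$ to $[M]$. Therefore $[M]$ maps to zero in $H_n(BG)$.

The bundle $TM=X\times_G\fl$ is pulled back from $BG$. So every Stiefel--Whitney
number of $M$ vanishes, and $M$ bounds by Thom's theorem \cite{Thom}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
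A closed oriented manifold is an oriented boundary if and only if its
Stiefel--Whitney and Pontryagin numbers vanish \cite{Wall}. For $M$, the former
vanish by Theorem~\ref{thm}. The latter vanish because the finite cover $X$ is
parallelizable.

A closed spin$^c$ manifold is a spin$^c$ boundary if and only if its
Stiefel--Whitney numbers and its rational characteristic numbers vanish
\cite[p.~337]{Sto}. The rational numbers are formed from the Pontryagin classes
and the first Chern class of the determinant line bundle. All these classes have
even degree, so in odd dimensions the rational numbers vanish for every spin$^c$
structure. Theorem~\ref{thm} now completes the proof.
\end{proof}

\end{document}
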